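# Dp-minimal fields have the exchange property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that algebraic closure satisfies exchange in every dp-minimal expansion of a field, in every characteristic. This answers a question of Johnson and extends his theorems on C-minimal and weakly o-minimal fields. We also show that every definable field endomorphism of a dp-minimal field, or of a field of finite Morley rank, is a power of Frobenius.

## 1. Introduction

Throughout, fields may carry extra structure, and "definable" allows parameters. A theory has the *exchange property* if, in every model,

$$b\in \operatorname{acl}(Aa)\setminus \operatorname{acl}(A)\ \Longrightarrow\ a\in\operatorname{acl}(Ab).$$

### Previous results

Exchange is classical for strongly minimal and o-minimal structures. Haskell and Macpherson proved it for P-minimal fields [HM97] and asked about C-minimal fields [HM94]. Johnson proved it for C-minimal fields [J24]. He then proved it for weakly o-minimal theories of ordered fields [J26], addressing a problem of Macpherson, Marker and Steinhorn. Acosta, Halevi, Hasson, Johnson and Peterzil extended that argument to functions into cuts, still in the weakly o-minimal setting [AHHJP].

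All these theories are dp-minimal. Johnson asks in [J24, §10] whether exchange can be proved for dp-minimal fields in general. To my knowledge, this has remained open.

### New results

**Theorem A.** *Every dp-minimal expansion of a field has the exchange property.*

There is no assumption on the characteristic or on the shape of definable sets. Besides the fields above, the theorem covers all VC-minimal fields. It also covers arbitrary dp-minimal expansions of algebraically closed fields, real closed fields, $\mathbb C((t))$ and $\mathbb R((t))$.

Exchange can fail in dp-rank 2: in $(\mathbb C,+,\cdot,\mathbb R)$, a generic element is not algebraic over its real part. Without a field, it can fail even in C-minimal structures [MS, Example 3.2].

**Theorem B.** *Let $K$ be an infinite field that is dp-minimal or has finite Morley rank. Every definable field endomorphism of $K$ is the identity in characteristic $0$, and is $x\mapsto x^{p^j}$ for some $j\in\mathbb Z$ in characteristic $p$.*

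Only positive characteristic is at issue here. The strongly minimal case is recorded in [J24, §10] as a well-known open problem.

**Corollary C.** *Dp-minimal fields are geometric. Every dp-minimal expansion of an integral domain has the exchange property.*

### Method

As in [SW], a failure of exchange gives a locally constant function $f$ with infinite image. The classification of dp-minimal fields leaves two cases.

In the first case, we find a cycle of points on a secant line of $f$ and obtain a forbidden vanishing sum (§3). Secant slopes were used for ordered fields in [J26, AHHJP].

In the second case, the field has many roots of unity. We show that the intersection of all definable valuation rings has a strongly minimal residue field, in a suitable sense (§5). The differences of $f$ then induce a ring homomorphism, which a point count over finite fields (§4) forces to be a power of Frobenius. This is incompatible with local constancy (§7).

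Steps 2 and 4 of Proposition 7.2 adapt Johnson's analysis of RV in [J24], and Step 3 is suggested by his proof of generic differentiability there. Lemma 6.1(c) is a variant of an argument of Simon [S13].

## 2. Preliminaries

Let $K$ be a highly saturated and strongly homogeneous model of a complete dp-minimal theory $T$ of infinite fields. A *model* means a small $|T|^+$-saturated elementary substructure of $K$.

Dp-minimal theories are NIP, and have the following standard properties [S15, OU].

- **(D1)** If $I,J$ are mutually indiscernible over $A$ and $a\in K$, then $I$ or $J$ is indiscernible over $Aa$.
- **(D2)** There are no two infinite, uniformly definable families of subsets of $K$, each pairwise disjoint, such that every member of the first meets every member of the second.
- **(D3)** Dp-minimality survives adding externally definable sets. It passes to the induced structure on a definable image of a definable subset of $K$.

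**Fact 2.1** (Johnson [J15, J18]). *An infinite dp-minimal field that is not strongly minimal has a canonical topology. This is an automorphism-invariant, non-discrete Hausdorff V-topology with a definable base. Moreover:*

1. *the boundary of an $A$-definable subset of the field is finite and lies in $\operatorname{acl}(A)$;*
2. *a definable family of subsets of the field has finitely many germs at $0$.*

Johnson proves that there are boundedly many germs. This gives (2), since equality of germs is definable.

A set $B$ is *bounded* if every neighbourhood of $0$ contains $cB$ for some $c\neq0$. In a V-topology, finite sets are bounded, as are finite unions, sums and products of bounded sets. The field is unbounded, and there is a bounded neighbourhood of $0$. If $W$ is a neighbourhood of $0$, then $\{1/x:x\notin W\}$ is bounded.

**Fact 2.2** (Johnson [J15, Theorem 1.2], [J23]). *$K$ has a henselian valuation, possibly trivial, whose residue field is algebraically closed, real closed, or elementarily equivalent to a finite extension of some $\mathbb Q_p$.*

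**Fact 2.3.**

1. *Dp-minimal valued fields are henselian* [JSW, J23].
2. *Infinite NIP fields of characteristic $p$ contain $\overline{\mathbb F}_p$* [KSW].
3. *In an NIP group, an intersection of uniformly definable subgroups of index at most $n$ is a finite subintersection* (Baldwin–Saxl; see [S15]).
4. *A definable abelian group $G$ in an NIP monster model has a smallest type-definable subgroup $G^{00}$ of bounded index. Some global type in $G$ is invariant over a small model and has stabilizer $G^{00}$* [HP, §5].

**Lemma 2.4.** *One of the following holds.*

- **(Sum)** *For every $n$ there is $m\geq1$ such that no non-empty sum of at most $n$ non-zero $m$-th powers is zero.*
- **(Root)** *There is a prime $p_0$ such that $K^\times$ has an element of order $n$ for every $n$ prime to $p_0$.*

*Proof.* Take the valuation of Fact 2.2. If its residue field is algebraically closed, Hensel's lemma gives (Root).

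Condition (Sum) is preserved by elementary equivalence. It also passes from a residue field to the valued field, on dividing by a term of least value. It holds in $\mathbb R$ with $m=2$.

In a finite extension of $\mathbb Q_p$, choose $p^e>n$. Choose $m$ so that the $m$-th power of every integral element is $0$ or $1$ modulo $p^e$. After division by a term of least value, a sum as in (Sum) is congruent modulo $p^e$ to one of $1,\dots,n$. So it is non-zero. ∎

**Lemma 2.5.** *If exchange fails, then $K$ is not strongly minimal, and some definable locally constant function $f:U\to K$ on an open set $U\subseteq K$ has infinite image.*

*Proof.* Strongly minimal theories have exchange, so Fact 2.1 applies. Suppose $b\in\operatorname{acl}(Aa)\setminus\operatorname{acl}(A)$ and $a\notin\operatorname{acl}(Ab)$. Let $b_1,\dots,b_n$ be the conjugates of $b$ over $Aa$. Choose a formula $\theta$ over $A$ such that $\theta(a,K)=\{b_1,\dots,b_n\}$ and every $\theta(x,K)$ has size $0$ or $n$.

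Since $a\notin\operatorname{acl}(Ab_l)$, the point $a$ is interior to each $\theta(K,b_l)$. So $x\mapsto\theta(x,K)$ is constant near $a$.

Some coefficient of $\prod_l(Y-b_l)$ is not algebraic over $A$. Taking this coefficient gives an $A$-definable function $f$, constant near $a$, with $f(a)\notin\operatorname{acl}(A)$. Let $U$ be the set of points near which $f$ is constant. Then $f(U)$ is $A$-definable and contains $f(a)$, so it is infinite. ∎

## 3. Fields satisfying (Sum)

**Proposition 3.1.** *If $K$ satisfies (Sum), then it has the exchange property.*

*Proof.* Otherwise take $f:U\to K$ from Lemma 2.5. By saturation there is a definable neighbourhood $W$ of $0$ such that $f$ has infinite image on

$$U_0=\{x: x+W\subseteq U\text{ and $f$ is constant on }x+W\}.$$

Fix a definable bounded neighbourhood $B$ of $0$, and a model $M$ over which $f,W,B$ are defined. Choose $x\in U_0$ with $y=f(x)\notin M$, and a model $N\supseteq Mx$. Choose $\varepsilon\neq0$ *infinitesimal over $N$*, meaning that $\varepsilon\in cB$ for all $c\in N^\times$.

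*Claim:* $(y+\varepsilon,\varepsilon)\equiv_M(y,\varepsilon)$.

Let $D\subseteq K^2$ be $M$-definable and contain $(y,\varepsilon)$. By Fact 2.1(2), the fibre $D_y$ has the same germ at $0$ as some $M$-definable set $E$. For $c\neq0$ put

$$Y_c=\{z:D_z\cap cB=E\cap cB\}.$$

The $M$-definable set $\bigcup_cY_c\setminus\bigcup_c\operatorname{int}(Y_c)$ is finite. Otherwise, by saturation, infinitely many of its points would lie in a single $Y_c$, and hence in its boundary.

Since $y\notin M$, we have $y\in\operatorname{int}(Y_c)$ for some $c$, which we may take in $N$. Then $y+\varepsilon\in Y_c$ and $\varepsilon\in D_y\cap cB=D_{y+\varepsilon}\cap cB$. This proves the claim.

Take $\tau\in\operatorname{Aut}(K/M\varepsilon)$ with $\tau(y)=y+\varepsilon$, and put $x'=\tau(x)$. Then $f(x')=y+\varepsilon$, so $x'-x\notin W$. Thus $1/(x'-x)$ lies in an $M$-definable bounded set. Hence the slope

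$$\lambda=\frac{\varepsilon}{x'-x}$$

is infinitesimal over both $N$ and $\tau(N)$.

So $\lambda$ and $\tau^{-1}(\lambda)$ are infinitesimal over $N$ and have the same type over $M$. Every $N$-definable subset of $K$ has the germ of an $M$-definable set, so they have the same type over $N$. Therefore

$$(x,\lambda)\equiv_M(x,\tau^{-1}\lambda)\equiv_M(x',\lambda).$$

Take $\rho\in\operatorname{Aut}(K/M\lambda)$ with $\rho(x)=x'$. It fixes $e=f(x)-\lambda x=f(x')-\lambda x'$. So it permutes $\{z\in U:f(z)-\lambda z=e\}$. This set has empty interior, because $f$ is locally constant and $\lambda\neq0$. It is therefore finite. Hence $\rho^n(x)=x$ for some $n\geq1$, and

$$\sum_{j<n}\frac{\rho^j(x'-x)}{x'-x}=0. \tag{1}$$

For each $m$, the cosets of $(K^\times)^m$ are disjoint and accumulate at $0$. By Fact 2.1(2) there are finitely many, so $\rho$ preserves each one. Thus every term of (1) is a non-zero $m$-th power for every $m$. This contradicts (Sum). ∎

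## 4. Automorphisms of $\overline{\mathbb F}_p$

**Fact 4.1** (Cafure–Matera [CM]). *Let $V$ be an absolutely irreducible affine variety over $\mathbb F_Q$, of dimension $r>0$ and degree $\delta$. If $Q>2(r+1)\delta^2$, then*

$$\bigl|\,\#V(\mathbb F_Q)-Q^r\bigr|\leq(\delta-1)(\delta-2)Q^{r-1/2}+5\delta^{13/3}Q^{r-1}.$$

In particular, $V(\mathbb F_Q)\neq\varnothing$ if $Q>10\delta^5$.

**Lemma 4.2.** *Let $q>1$ be a power of $p$, and let $b,c$ be indeterminates. The polynomial $G(X)=X^{q+1}-X^2+bX+c$ has Galois group $S_{q+1}$ over $\overline{\mathbb F}_p(b,c)$.*

*Proof.* The polynomial $G$ is irreducible, being monic and linear in $c$. It is separable since $G'\neq0$. If $x$ is a root, then $\overline{\mathbb F}_p(b,c,x)=\overline{\mathbb F}_p(b,x)$, with $b,x$ algebraically independent. Over this field,

$$\frac{G(X)}{X-x}=\frac{X^{q+1}-x^{q+1}}{X-x}-(X+x)+b$$

is irreducible, being monic and linear in $b$. So the Galois group is 2-transitive.

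Modulo $(b,c)$ we have $G\equiv X^2(X^{q-1}-1)$. By Hensel's lemma, $G$ factors over $\overline{\mathbb F}_p[[b,c]]$ into $q-1$ linear factors and a monic quadratic congruent to $X^2$. If the quadratic split over the fraction field, both its roots would lie in the ideal $(b,c)$, since the ring is integrally closed. Then $c=G(0)\in(b,c)^2$, which is false. So the Galois group contains a transposition. Being 2-transitive, it contains all transpositions. ∎

**Proposition 4.3.** *Suppose $\alpha\in\operatorname{Aut}(\overline{\mathbb F}_p)$ is not an integer power of Frobenius. For every $m\geq1$ there are $\beta\in\{\alpha,\alpha^{-1}\}$ and $b,c\in\overline{\mathbb F}_p$ such that*

$$x\beta(x)-x^2+bx+c=0 \tag{2}$$

*has at least $m$ solutions and at least $m$ non-solutions in $\overline{\mathbb F}_p$.*

*Proof.* Regard $\alpha$ as an element of $\widehat{\mathbb Z}\setminus\mathbb Z$, and put $C=10m+9$. Choose $n_0$ such that $\alpha$ is not congruent modulo $n_0$ to any integer of absolute value less than $m$. Put $n_1=n_0\cdot C!$ and choose an integer $a_1\equiv\alpha\pmod{n_1}$.

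By Dirichlet's approximation theorem, there are integers $d,e$ with $1\leq d\leq C$ and $|da_1/n_1-e|\leq1/C$. Put $n=n_1/d$ and $a=a_1-en$. Then $n_0\mid n$, and

$$\alpha\equiv a\pmod n,\qquad m\leq|a|\leq n/C.$$

Let $q=p^{|a|}$ and $Q=p^n$. Then $q\geq2^m$ and $Q\geq q^C$. One of $\alpha,\alpha^{-1}$, which we call $\beta$, acts on $\mathbb F_Q$ as $x\mapsto x^q$.

With $G$ as in Lemma 4.2, let $V$ be the algebraic set in the variables $b,c,x_1,\dots,x_m,z$ given by

$$G(x_1)=\dots=G(x_m)=0,\qquad z\prod_{i<j}(x_i-x_j)=1.$$

The ring $\overline{\mathbb F}_p[b,c,x_1,\dots,x_m]/(G(x_1),\dots,G(x_m))$ is finite and free over $\overline{\mathbb F}_p[b,c]$. So every component of $V$ dominates the $(b,c)$-plane. The components therefore correspond to Galois orbits of $m$-tuples of distinct roots of $G$. By Lemma 4.2, $V$ is absolutely irreducible of dimension 2.

By Bézout's inequality, the degree of $V$ satisfies

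$$\delta\leq(q+1)^m\Bigl(1+\binom m2\Bigr)\leq q^{2m+1}.$$

Hence $Q>10\delta^5$, and $V$ has an $\mathbb F_Q$-point. For its coordinates $b,c$, equation (2) has at least $m$ solutions in $\mathbb F_Q$. It has at most $q+1$ solutions there, and $Q-q-1\geq m$. ∎

## 5. The intersection of the definable valuation rings

In Lemmas 5.1–5.3, $F$ is any dp-minimal field satisfying (Root). Let $\mu$ be its group of roots of unity, and let $\mathbb Z[\mu]$ be the subring of $F$ that $\mu$ generates.

Every field receiving a homomorphism from $\mathbb Z[\mu]$ has elements of infinitely many prime multiplicative orders. Hence $\mathbb Z[\mu]$ has no non-zero finite modules, and every valuation on $F$ has infinite residue field.

Call a definable group *connected* if it has no proper definable subgroup of finite index.

**Lemma 5.1.** *The connected definable subgroups of $(F,+)$ form a chain. For every definable subgroup $A$ of $(F,+)$, the group $A^0=\bigcap_{\zeta\in\mu}\zeta A$ is definable, connected and of finite index in $A$. Consequently, $\{t:tA^0\subseteq A^0\}$ is a definable valuation ring, and the definable valuation rings form a chain.*

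*Proof.* Let $A,B$ be definable subgroups. Apply (D2) to the cosets of $A$ and of $B$ in $A+B$. It shows that $A\cap B$ has finite index in $A$ or in $B$, which proves the first assertion.

By compactness there is $n$ such that, for every $t\neq0$, one of $[A:A\cap tA]$ and $[tA:A\cap tA]$ is at most $n$. If $t\in\mu$, iterating multiplication by $t$ shows that both indices are finite. Their ratio is a homomorphism $\mu\to\mathbb Q_{>0}$, and so it is trivial. Thus both indices are at most $n$. By Fact 2.3(3), $A^0$ is definable and has finite index in $A$.

If $B\leq A^0$ is definable of finite index, then $A^0/B^0$ is a finite $\mathbb Z[\mu]$-module. Hence $B=A^0$, and $A^0$ is connected.

Finally, $tA^0$ and $A^0$ are comparable for every $t\neq0$, and every definable valuation ring $\mathcal O$ satisfies $\mathcal O^0=\mathcal O$. ∎

A set $X$ *cuts* a set $Y$ if $Y$ meets both $X$ and its complement.

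**Lemma 5.2.** *Let $\mathcal O$ be a definable valuation ring of $F$, with maximal ideal $\mathfrak n$. Every definable $X\subseteq F$ cuts only finitely many cosets of $\mathfrak n$.*

*Proof.* We may assume that $F$ is a monster model. The additive group $\mathcal O^{00}$ is invariant under multiplication by units, so it is an ideal. Since the residue field is infinite, $\mathcal O^{00}=\mathcal O$. As $\mathfrak n$ is a union of groups $c\mathcal O$, it follows that $\mathfrak n^{00}=\mathfrak n$.

By Fact 2.3(4), some global type $\mathfrak q$ in $\mathfrak n$ is invariant under translation by $\mathfrak n$ and invariant over a small model $M$. We may assume that $X$ and $\mathcal O$ are defined over $M$.

If the lemma fails, there is an $M$-indiscernible sequence $I=(x_n,x_n')_{n<\omega}$ with

$$x_n\in X,\qquad x'_n\notin X,\qquad x_n-x'_n\in\mathfrak n,\qquad x_n-x_m\notin\mathfrak n\quad(n\neq m).$$

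Let $J=(t_n)$ be a Morley sequence of $\mathfrak q$ over $MI$. Then $I,J$ are mutually indiscernible over $M$.

The sequence $I$ is not indiscernible over $M\cup\{x_0+t_1\}$, so $J$ is. Since $(x_0+t_1)-t_1\in X$, we get $x_0+t_1-t_0\in X$. In the same way, $x'_0+t_1-t_0\notin X$. But $t_1$ and $t_1+x'_0-x_0$ have the same type over $MIt_0$, a contradiction. ∎

We use the following observation twice. Let $\mathcal O$ be any valuation ring, with maximal ideal $\mathfrak n$. Suppose $a,b\in\mathcal O$, with $a+\mathfrak n\subseteq X$ and $(b+\mathfrak n)\cap X=\varnothing$. Then

$$U=\Bigl\{\frac{x-a}{x-b}:x\in X\Bigr\}\quad\text{satisfies}\quad\mathfrak n\subseteq U\subseteq\mathcal O. \tag{3}$$

Indeed, $(x-a)/(x-b)=1+(b-a)/(x-b)\in\mathcal O$. Each $z\in\mathfrak n$ arises from $x=(a-bz)/(1-z)\in a+\mathfrak n$.

**Lemma 5.3.** *Let $\mathcal O$ be a valuation ring of $F$, not necessarily definable, such that $(F,\mathcal O)$ is dp-minimal. Let $\kappa=\mathcal O/\mathfrak n$ be its residue field, with the structure induced from $(F,\mathcal O)$. Suppose $X$ is definable in $F$, and both $X\cap\mathcal O$ and $\mathcal O\setminus X$ have infinite image in $\kappa$. Then $\kappa$ is not strongly minimal, and $\mathcal O$ contains a valuation ring definable in $F$.*

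*Proof.* Bars denote images in $\kappa$. By Lemma 5.2, applied in $(F,\mathcal O)$, the set $\overline{X\cap\mathcal O}$ is infinite and coinfinite. So $\kappa$ is not strongly minimal, and it has a canonical topology.

Choose $a,b\in\mathcal O$ with $a+\mathfrak n\subseteq X$ and with $\bar b$ interior to $\kappa\setminus\overline{X\cap\mathcal O}$. The set $U$ in (3) is definable in $F$, and $\bar U$ is infinite and bounded.

The set $\bar U$ has finitely many isolated points. For each such point $\bar e$, choose $c\in\mathcal O^\times$ with $(\bar e+\bar c\bar U)\cap\bar U=\{\bar e\}$, and remove $e+cU$ from $U$. This removes exactly $U\cap(e+\mathfrak n)$. The resulting set $V$ is definable in $F$. Its image $\bar V$ is non-empty and bounded, and has no isolated points.

Let $a_1+\mathfrak n,\dots,a_n+\mathfrak n$ be the cosets cut by $V$. Fix a prime $\ell\neq p_0$. The roots of unity of $\ell$-power order form a divisible group, so they act trivially on any finite set. By Fact 2.1(2), they fix the germ of $\bar V-\bar a_j$ at $0$.

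Take $s\in\mathcal O$ with $\bar s\in\bar V-\bar a_j$ non-zero and sufficiently small. Then

$$\bar a_j+\bar\zeta\bar s\in\bar V\setminus\{\bar a_1,\dots,\bar a_n\}\qquad\text{whenever }\zeta^\ell=1.$$

So each coset $a_j+\zeta s+\mathfrak n$ lies in $V$. Summing over $\zeta$ shows that every element of $\ell a_j+\mathfrak n$ is a sum of $\ell$ elements of $V$.

Let $S$ be the set of sums of $\ell n+1$ elements of $V$. In such a sum, either some term lies in an uncut coset, or $\ell$ terms lie in the same coset $a_j+\mathfrak n$. In both cases the whole coset of the sum lies in $S$. Thus $S+\mathfrak n=S$.

The group $A=\{z:z+S=S\}$ is definable in $F$, and $\mathfrak n\subseteq A\subseteq S-S\subseteq\mathcal O$. Since $\bar A$ is bounded, $A$ has infinite index in $\mathcal O$.

If $t\notin\mathcal O$, then $tA\supseteq t\mathfrak n\supseteq\mathcal O$. So $A$ has infinite index in $tA$, and $tA^0\not\subseteq A^0$. Hence the valuation ring $\{t:tA^0\subseteq A^0\}$ of Lemma 5.1 lies in $\mathcal O$. ∎

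**From here to the end of §7, assume that $K$ satisfies (Root).** Let $(\mathcal O_i)_i$ be the chain of $\varnothing$-definable valuation rings of $K$, including $K$ itself. Write $v_i,\mathfrak m_i,k_i$ for their valuations, maximal ideals and residue fields. As in [J15], put

$$R=\bigcap_i\mathcal O_i.$$

This is a valuation ring with maximal ideal $\mathfrak m=\bigcup_i\mathfrak m_i$. Write $v$ for its valuation and $k$ for its residue field. Both $R$ and $R^\times$ are type-definable over $\varnothing$, but they need not be definable.

The valuation rings defined by instances of one formula intersect in some $\mathcal O_i$. So $R$ lies in every definable valuation ring.

Call a definable set $X\subseteq K$ *wide* if $X\cap R$ has infinite image in $k$.

**Theorem 5.4.** *A definable subset of $K$ and its complement cannot both be wide.*

*Proof.* Suppose $X$ and $K\setminus X$ are wide.

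*Step 1: $R$ is externally definable.* A coset of $\mathfrak m$ cut by $X$ contains a cut coset of some $\mathfrak m_i$. By Lemma 5.2, at most $|T|$ cosets of $\mathfrak m$ are cut. By saturation, a wide set meets more than $|T|$ residue classes. So (3) gives a definable set $U$ with $\mathfrak m\subseteq U\subseteq R$.

We may assume that $R$ is not definable. It suffices to show that

$$\{yz\in U:z\in R\}\cup\{yz\notin U:z\in K\setminus R\}$$

is finitely satisfiable in the variable $y$. Given finitely many $z_j\notin R$, choose $i$ with all $z_j\notin\mathcal O_i$. Choose $c\in\mathfrak m\setminus\mathfrak m_i$. Then $cR\subseteq\mathfrak m\subseteq U$. Also $c\in\mathcal O_i^\times$, so $cz_j\notin\mathcal O_i\supseteq U$.

*Step 2: a smaller definable valuation ring.* By (D3), $(K,R)$ is dp-minimal. By Lemma 5.3, $k$ has a canonical topology. Let $B$ be a definable bounded neighbourhood of $0$ in $k$. Let $(K^*,R^*)$ be a $|K|^+$-saturated elementary extension of $(K,R)$.

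By the properties of bounded sets, $\bigcup_{c\in k^\times}cB^*$ is a valuation ring of $k^*$ containing $k$. It is proper by saturation. It is externally definable, being a directed union of uniformly definable sets.

Its preimage $R'\subsetneq R^*$ is thus a valuation ring, and $(K^*,R')$ is dp-minimal. We have $R\subseteq R'$ and $R^\times\subseteq R'^\times$. So $X^*$ and its complement each meet infinitely many residue classes of $R'$. By Lemma 5.3, $R'$ contains a valuation ring definable in $K^*$ in the original language.

However, $R$ lies in every valuation ring definable in the original language. This is a first-order scheme about $(K,R)$, so it also holds for $R^*$. This contradicts $R'\subsetneq R^*$. ∎

Since $R$ and $R^\times$ are type-definable, compactness gives a uniform version.

**Corollary 5.5.** *For every definable family of subsets of $K$ there is $n$ such that, for each member $X$, either $X\cap R$ or $R\setminus X$ meets fewer than $n$ residue classes.*

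## 6. Generic elements and new values

By Theorem 5.4, the wide sets form a global type $\mathfrak p$. It is definable over $\varnothing$, since wideness of a set and wideness of its complement are complementary type-definable conditions. It concentrates on $R^\times$. It is invariant under $x\mapsto1/x$, and under $x\mapsto ax+b$ for $a\in R^\times$ and $b\in R$.

Call $x$ *generic over $A$* if $x\models\mathfrak p|A$. Call $u\in K^\times$ *new over a model $M$* if $v(u)\notin v(M^\times)$. By saturation of $M$, this is equivalent to $v_i(u)\notin v_i(M^\times)$ for some $i$.

An element generic over $A$ is generic over some model containing $A$. Likewise, a sequence indiscernible over $A$ is indiscernible over some model containing $A$. We also use four basic properties.

**(G1)** *The terms of an infinite $A$-indiscernible sequence in $R$ with distinct residues are generic over $A$.* Every $A$-definable set containing them is wide.

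**(G2)** *If $a\in R$ is not generic over a model $M$, then $a\in M+\mathfrak m$.* The element $a$ lies in an $M$-definable set meeting finitely many residue classes. By saturation, $M$ has representatives of all these classes.

**(G3)** *If $x$ is generic over $A$ and $y$ is generic over $Ax$, then $x$ is generic over $Ay$.* Take a Morley sequence $(a_r)_{r\in\mathbb Q}$ over $A$, and apply (G1) to $(a_r)_{r<1}$ over $Aa_1$.

**(G4)** *Let $h$ be definable over a model $M$, and let $x$ be generic over $M$ with $h(x)\neq0$. Then $v(h(x))$ lies in $v(M^\times)$ and does not depend on $x$.* If $x'$ is generic over $Mx$, then $(x,x')\equiv_M(x',x)$ by (G3). So $v_i(h(x))=v_i(h(x'))$. Hence $v_i(h(x))$ is independent of $x$ and is fixed by $\operatorname{Aut}(K/M)$.

**Lemma 6.1.** *Let $u$ be new over a model $M$.*

(a) *$tu\equiv_Mu$ for all $t\in R^\times$.*

(b) *If $t$ is generic over $Mu$, then $u$ is new over some model containing $Mt$.*

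(c) *Every $x$ generic over $M$ is generic over $Mu$. In particular, no element of $\operatorname{dcl}(Mu)$ is generic over $M$.*

*Proof.* Fix $i$ with $v_i(u)\notin v_i(M^\times)$. Let $I=(u_r)_{r\in\mathbb Q}$ be a coheir sequence over $M$ with $u_0=u$. By finite satisfiability, the values $v_i(u_r)$ are distinct, and hence strictly monotone. Let $J=(t_n)$ be a Morley sequence of $\mathfrak p$ over $MI$. Then $I,J$ are mutually indiscernible over $M$.

(a) We have $v_i(ut_0)=v_i(u_r)$ only for $r=0$. By (D1), $J$ is indiscernible over $M\cup\{ut_0\}$. So $u\equiv_Mut_0/t_1$. Thus $u\equiv_Msu$ for every $s$ generic over $Mu$. The same holds for $tu$, which is also new. For $s$ generic over $Mut$ we get $tu\equiv_Mstu\equiv_Mu$.

(b) Since $t\equiv_{Mu}t_0$, we may assume $t=t_0$. Then $I$ is indiscernible over some model containing $Mt$, and $u$ is new over that model.

(c) Suppose $\theta(x,u)$ holds, where $\theta$ is over $M$ and $\theta(K,u)$ is not wide. Choose $I$ to come from a coheir sequence $(u_r,x_r)_{r\in\mathbb Q}$ with $(u_0,x_0)=(u,x)$. By finite satisfiability, the $x_r$ have distinct residues. By (G1), applied to $(x_r)_{|r|<1}$, the element $x$ is generic over $Mu_{-1}u_1$.

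So there is $u'$ with $(u',t_0)\equiv_{Mu_{-1}u_1}(u,x)$. The value $v_i(u')$ lies strictly between $v_i(u_{-1})$ and $v_i(u_1)$, so $I$ is not indiscernible over $Mu'$. The set $\theta(K,u')$ contains $t_0$ and is not wide, so $J$ is not indiscernible over $Mu'$ either. This contradicts (D1). ∎

**Lemma 6.2.** *Let $g:K\to K$ be definable over a model $M$, and suppose $g(a)$ is generic over $M$. Then there are $b\in K$ and $c\in K^\times$ such that the global type $b+c\mathfrak p$ extends $\operatorname{tp}(a/M)$ and $g_*(b+c\mathfrak p)=\mathfrak p$.*

*Proof.* Take a coheir sequence $(a_r)_{r\in\mathbb Q}$ over $M$ with $a_0=a$. The elements $g(a_r)$ have distinct residues. Choose a model $M'\supseteq Ma_{-1}a_1$ over which $(a_r)_{|r|<1}$ is indiscernible. By (G1), $g(a)$ is generic over $M'$.

By Lemma 6.1(c), neither $a-a_{-1}$ nor $a-a_1$ is new over $M'$. So $v(a_r-a_{-1})$ and $v(a_r-a_1)$ are constant for $|r|<1$. By indiscernibility of the whole sequence, $v(a_s-a_r)$ is the same for all $r<s$.

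Put $b=a_{-1}$ and $c=a_1-a_{-1}$. The elements $(a_r-b)/c$ lie in $R$ and have distinct residues. By (G1), $(a-b)/c$ is generic over $M'$. The $M'$-definable types $g_*(b+c\mathfrak p)$ and $\mathfrak p$ then agree over $M'$, so they are equal. ∎

**Lemma 6.3.** *Let $d:K\to K$ be definable over a model $M$. Let $x$ be generic over $M$ with $d(x)\neq0$, and let $u\in\mathfrak m\cap M$. Then $d(x+u)/d(x)\in1+\mathfrak m$.*

*Proof.* By (G4), we may scale $d$ so that $d(x)\in R^\times$. The sets

$$H_j=\{w\in R: d(y+w)-d(y)\in\mathfrak m_j\text{ for $y$ generic over }Mw\}$$

form a chain of relatively definable subgroups of $R$. Suppose that $u$ lies in none of them.

The group $R$ has no proper relatively definable subgroup of finite index, because $\mathfrak p$ is translation-invariant. So each $H_j\cap uR$ has infinite index in $uR$. By compactness, there are $w_n\in uR$ for $n<\omega$ with $w_n-w_m\notin H_j$ for all $j$ and all $n\neq m$.

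Fix $i$ with $u\in\mathfrak m_i$. For $y$ generic over $M$ and all the $w_n$, the elements $d(y+w_n)\in R$ have distinct residues. So $d(y+\mathfrak m_i)$ is wide. By invariance, this holds for every $y$ generic over $M$.

Take a Morley sequence $(y_n)$ of $\mathfrak p$ over $M$, and distinct elements $c_m$ generic over $M$ and all the $y_n$. Every set $y_n+\mathfrak m_i$ meets every set $d^{-1}(c_m)$. This contradicts (D2). ∎

## 7. Fields satisfying (Root)

Let $p$ be the characteristic exponent of $k$, so $p=1$ in characteristic $0$. Below, $q$ and $q'$ denote positive integers that are powers of $p$.

**Lemma 7.1.** *Let $E$ be an interpretable field with the same characteristic as $k$. Let $\pi,\sigma:R\to E$ be ring homomorphisms that agree on $R^\times$ with definable functions. Then there are $q,q'$ such that $\sigma(t)^{q'}=\pi(t)^q$ for all $t\in R^\times$.*

*Proof.* It suffices to prove the identity for infinitely many units with distinct residues. It then holds for generic elements, and every unit is a product of two generic elements. In characteristic $0$, use the positive integers.

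Suppose $p>1$, and choose $i$ with $p\in\mathfrak m_i$. By Fact 2.3, $k_i$ contains $\overline{\mathbb F}_p$ and $\mathcal O_i$ is henselian. So $K$, and hence $R$, contains the full group $\mu'$ of roots of unity of order prime to $p$. Its elements have distinct residues. Let $S$ be the subring it generates.

The kernels of $\pi|_S$ and $\sigma|_S$ are prime ideals containing $p$. They are maximal, since $S/pS$ is integral over $\mathbb F_p$. Both lie in $\mathfrak m\cap S$, so both equal it. Therefore $\sigma=\alpha\circ\pi$ on $S$, for some automorphism $\alpha$ of $\pi(S)=\overline{\mathbb F}_p$.

Suppose $\alpha$ is not an integer power of Frobenius. Apply Proposition 4.3, substituting $x=\alpha(y)$ when $\beta=\alpha^{-1}$. For every $n$, we obtain a polynomial $P\in E[X,Y]$ of degree 2 such that $P(\pi(t),\sigma(t))=0$ holds for at least $n$ elements of $\mu'$ and fails for at least $n$. This contradicts Corollary 5.5.

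So $\alpha$ is a power of Frobenius, which gives the identity on $\mu'$. ∎

**Proposition 7.2.** *Let $f:K\to K$ be definable over a model $M$. Let $x$ be generic over $M$, and let $N\supseteq Mx$ be a model. Put $\varphi(z)=f(x+z)-f(x)$. If $u\in\mathfrak m$ is new over $N$ and $\varphi(u)\neq0$, then there are $q,q'$ with*

$$q'\,v(\varphi(u))-q\,v(u)\in v(N^\times).$$

*Proof.* By Lemma 6.1(a), $\varphi(tu)\neq0$ for all $t\in R^\times$. Consider the definable function

$$h(t)=\varphi(tu)/\varphi(u).$$

*Step 1: $h(R^\times)\subseteq R^\times$.* Let $(s,s')$ be a Morley sequence of $\mathfrak p$ over a model containing $Nu$. By (G4), $v(\varphi(s'su))=v(\varphi(su))$. Since $su\equiv_Nu$, it follows that $v(\varphi(s'u'))=v(\varphi(u'))$ whenever $u'\equiv_Nu$ and $s'$ is generic over $Nu'$.

For $t\in R^\times$ and $s'$ generic over $Nut$, this gives

$$v(\varphi(tu))=v(\varphi(s'tu))=v(\varphi(u)).$$

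*Step 2: multiplicativity.* Let $t$ be generic over $Nu$. By Lemma 6.1(b), $u$ is new over a model $N'\supseteq Nt$. By Lemma 6.1(c) and (G2), there are $c\in N'$ and $i$ with

$$\varphi(tu)/\varphi(u)\in c+\mathfrak m_i.$$

By Lemma 6.1(a), this remains true with $su$ in place of $u$, for any $s\in R^\times$. Thus

$$h(st)\equiv h(s)h(t)\pmod{\mathfrak m_i}\qquad\text{for all }s\in R^\times. \tag{4}$$

The same $i$ works for all $t$ generic over $Nu$, since these are conjugate over $Nu$. The set of $t\in R^\times$ satisfying (4) is closed under products. So it is all of $R^\times$.

*Step 3: additivity.* Again let $t$ be generic over $Nu$. By Lemma 6.1(c), $x$ is generic over $Mu$. By (G3), it is generic over $Mut$, and hence over a model containing $Mut$.

Apply Lemma 6.3 over that model to $d(z)=f(z+tu)-f(z)$. We have $d(x)=\varphi(tu)$ and $d(x+u)=\varphi((1+t)u)-\varphi(u)$. Therefore

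$$h(1+t)\equiv1+h(t)\pmod{\mathfrak m}. \tag{5}$$

Enlarge $\mathfrak m_i$ so that (5) holds modulo $\mathfrak m_i$ and $k_i$ has the same characteristic as $k$. Again, one $i$ works for all generic $t$. Let $\pi:R\to k_i$ be the residue map. By (4), $\sigma=\pi\circ h$ is a homomorphism $R^\times\to k_i^\times$.

For $a\in R^\times$ and $t$ generic over $Nua$, equation (5) gives

$$\sigma(t+a)=\sigma(a)\,\sigma(1+t/a)=\sigma(t)+\sigma(a).$$

Now let $a=a_1+\dots+a_n$ be a sum of units. For $t$ generic over $Nua_1\dots a_n$, induction gives $\sum_l\sigma(a_l)=\sigma(t+a)-\sigma(t)$. So $\sum_l\sigma(a_l)$ depends only on $a$. Every element of $R$ is a sum of units, so $\sigma$ extends to a ring homomorphism $R\to k_i$.

*Step 4: conclusion.* Take $q,q'$ from Lemma 7.1, and put $\psi(z)=\varphi(z)^{q'}/z^q$. Then

$$\psi(su')/\psi(u')\in1+\mathfrak m\qquad\text{for all }s\in R^\times \tag{6}$$

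holds for $u'=u$, and hence for every $u'\equiv_Nu$.

We must show that $\psi(u)$ is not new over $N$. Suppose it is. Take a model $N'\supseteq Nu$ and $t$ generic over $N'$. By Lemma 6.1(a), $t\psi(u)\equiv_N\psi(u)$. So $t\psi(u)=\psi(u')$ for some $u'\equiv_Nu$.

Now $t\in\operatorname{dcl}(N'u')$, so $u'$ is not new over $N'$, by Lemma 6.1(c). Choose $s\in R^\times$ with $su'\in N'$. By (6), the element $\psi(su')/\psi(u)$ of $N'$ lies in $t+\mathfrak m$. This contradicts the genericity of $t$. ∎

**Proposition 7.3.** *If $K$ satisfies (Root), then it has the exchange property.*

*Proof.* Otherwise take $f:U\to K$ from Lemma 2.5.

*Normalization.* As $K$ is not strongly minimal, Theorem 5.4 gives $R\neq K$. So some $\mathfrak m_i$ is non-zero. It is an infinite definable subgroup, hence open. Therefore $\mathcal O_i$ and $R$ are bounded.

Since $f(U)$ has interior, an affine change in the target gives $R\subseteq f(U)$. Extend $f$ by $0$ outside $U$. Apply Lemma 6.2 to a point of $U$ with generic image. After an affine change in the source, we have

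$$U\in\mathfrak p,\qquad f_*\mathfrak p=\mathfrak p.$$

Let $M$ be a model over which $f$ and $U$ are defined. Take $x$ generic over $M$ and a model $N\supseteq Mx$. Put $\varphi(z)=f(x+z)-f(x)$. As $f$ is constant near $x$, there is $e\in N^\times$ such that $\varphi$ vanishes on $e\mathcal O_i\supseteq eR$.

By saturation, choose $w\neq0$ with $v(w)>v(N^\times)$. We will find $u\in\mathfrak m$, new over $N$, with $v(\varphi(u))=v(w)$.

*Construction of $u$.* By Lemma 6.1(c), $x$ is generic over $Mw$. Take a model $M_1\supseteq Nw$ and $t$ generic over $M_1$. By (G3), $x$ is generic over $Mwt$. Hence so are $f(x)$ and $f(x)+wt$. Thus there is $a\equiv_{Mw}x$ with $f(a)=f(x)+wt$.

The $M_1$-definable function $g(z)=(f(z)-f(x))/w$ satisfies $g(a)=t$. Apply Lemma 6.2 over $M_1$ to obtain $b$ and $c$. Let $(s_0,s_1)$ be a Morley sequence of $\mathfrak p$ over $M_1bc$, and put $x'=b+cs_0$.

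Both $x'$ and $x'+cs_1$ realize $\operatorname{tp}(a/M_1)$. They therefore lie in $R$, so $c\in R$. Moreover, $g(x'+cs_1)$ is generic over $g(x')\in R$, so these two elements differ by a unit. That is,

$$v\bigl(f(x'+cs_1)-f(x')\bigr)=v(w).$$

Apply an automorphism over $Mw$ sending $x'$ to $x$, and let $c'\in R$ be the image of $c$. Then $v(\varphi(c's))=v(w)$ for every $s$ generic over $Mwxc'$. Take $s$ generic over $Nwc'$ and put $u=c's$. Thus $v(\varphi(u))=v(w)$.

The element $u$ is new over $N$. Otherwise $c'\in c_0R^\times$ for some $c_0\in N^\times$. Then $u/c_0$ would be generic over $N$, and (G4) would give $v(w)\in v(N^\times)$. In particular $u$ is not a unit, so $u\in\mathfrak m$.

*Contradiction.* Since $\varphi(u)\neq0$, we have $v(u)<v(e)$. Proposition 7.2 gives $q,q'$ and $\gamma\in v(N^\times)$ with

$$v(w)\leq q'v(w)=q\,v(u)+\gamma<q\,v(e)+\gamma\in v(N^\times).$$

This contradicts the choice of $w$. ∎

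## 8. Proofs of the main results

*Proof of Theorem A.* Finite fields are trivial. For infinite fields, combine Lemma 2.4 with Propositions 3.1 and 7.3. ∎

*Proof of Theorem B.* We may assume that $K$ is highly saturated. It has no proper infinite definable subfield $F$, since $F\times F$ would inject definably into $K$, and more precisely:

- if $K$ is dp-minimal, such an injection contradicts (D2);
- if $K$ has finite Morley rank, then $[K:F]$ is finite by rank considerations and $F$ is algebraically closed [P], so $F=K$.

Hence a definable endomorphism $\sigma$ is onto, and two definable endomorphisms that agree on an infinite set are equal. This settles characteristic $0$. Assume that the characteristic is $p>0$.

If $K$ is dp-minimal, then (Sum) fails, so (Root) holds. Apply Lemma 7.1 with $E=K$ and $\pi$ the inclusion. It gives $\sigma(t)^{q'}=t^q$ on the infinite set $R^\times$, and hence on $K$.

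Suppose $K$ has finite Morley rank. Then it is algebraically closed and eliminates $\exists^\infty$ [P]. It suffices to show that $\alpha=\sigma|_{\overline{\mathbb F}_p}\in\widehat{\mathbb Z}$ lies in $\mathbb Z$. Suppose not. By Proposition 4.3, after possibly inverting $\sigma$, there are $b,c\in\overline{\mathbb F}_p$ such that $\sigma(x)=x-b-c/x$ on an infinite definable set $X\subseteq K^\times$.

Among all sets $Y=a_1X+\dots+a_nX$, choose one of maximal Morley rank. For every $z\in K$, the map $(y,x)\mapsto y+zx$ is not injective on $Y\times X$. So $z$ is a quotient of an element of $Y-Y$ by a non-zero element of $X-X$.

Let $L$ be the countable field generated over $\overline{\mathbb F}_p$ by all $\sigma^j(a_l)$. For every $z$, the elements $z,\sigma(z),\dots,\sigma^{2n+2}(z)$ lie in a field generated over $L$ by $2n+2$ elements of $X$. So they are algebraically dependent over $L$. By compactness, a single non-zero polynomial witnesses this for all $z$.

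By Artin's theorem on algebraically dependent additive maps, this polynomial can be taken additive [L, VI.12]. By linear independence of characters, two of the maps $z\mapsto\sigma^i(z)^{p^j}$ coincide. Hence $d\alpha\in\mathbb Z$ for some $d>0$. Since $\widehat{\mathbb Z}/\mathbb Z$ is torsion-free, $\alpha\in\mathbb Z$, a contradiction. ∎

*Proof of Corollary C.* Dp-minimal fields eliminate $\exists^\infty$ [J15], so by Theorem A they are geometric.

Let $D$ be a dp-minimal expansion of a domain, and give its fraction field $F$ the induced structure. Suppose two formulas witnessed a failure of dp-minimality in $F$. The elements realizing any finite part of the pattern have a common denominator. Treating that denominator as an extra parameter gives arbitrarily large finite patterns in $D$ for two fixed formulas, which is impossible.

So $F$ is dp-minimal and has exchange. Algebraic closure in $D$ is the restriction to $D$ of algebraic closure in $F$, so $D$ has exchange too. ∎
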